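\documentclass[12pt,reqno]{amsart}
\usepackage[letterpaper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{rmks}{Remarks}
\newcommand{\R}{\mathbb{R}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title[Stationary domains for Robin problems]{Rigidity of convex and of stable stationary domains for the Robin torsion and the first Robin eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension and for every Robin coefficient $\beta>0$, a smooth convex domain which is stationary under a volume constraint for the Robin torsional rigidity, or for the first Robin eigenvalue, is a ball. Convexity can be relaxed to explicit negative lower bounds on the curvatures. In dimensions $n\ge3$ we show, with no geometric or topological hypothesis, that every stable stationary domain is a ball; in particular, there are no other smooth local optimizers. In the plane, we show that every simply connected stationary domain for the first Robin eigenvalue is a disk.
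\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the Robin problem
\begin{equation}\label{eqState}
\begin{cases}
\Delta u+f(u)=0,\quad u>0 & \text{in }\overline\Omega,\\
\partial_\nu u+\beta u=0 & \text{on }\partial\Omega.
\end{cases}
\end{equation}
Here $\beta>0$, $\nu$ is the outer unit normal, and $\Omega\subset\R^n$, $n\ge2$, is a \emph{smooth domain}, by which we mean a bounded connected open set of class $C^{2,\alpha}$. The two main examples are the torsion function ($f\equiv1$) and the first eigenfunction ($f(u)=\lambda u$).

Both come from the family of variational problems
\begin{equation}\label{eqLambda}
\Lambda_q(\Omega):=\min\Big\{\int_\Omega|\nabla v|^2dx+\beta\int_{\partial\Omega}v^2d\sigma:\ v\in H^1(\Omega),\ \int_\Omega|v|^qdx=1\Big\},
\end{equation}
with $1\le q\le2$. The number $1/\Lambda_1$ is the Robin torsional rigidity, and $\Lambda_2$ is the first Robin eigenvalue. It is standard that \eqref{eqLambda} has a unique nonnegative minimizer, which belongs to $C^2(\overline\Omega)$ and solves \eqref{eqState} with $f(t)=\Lambda_q(\Omega)t^{q-1}$. Balls minimize $\Lambda_q$ at fixed volume. This is due to Bossel \cite{Bos86} and Daners \cite{Dan06} for $q=2$, and to Bucur and Giacomini \cite{BG15} in general.

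The first variation of $\Lambda_q$ under volume-preserving deformations vanishes exactly when the minimizer satisfies
\begin{equation}\label{eqOver}
|\nabla u|^2-2\beta^2u^2+\beta Hu^2-2F(u)=-C\quad\text{on }\partial\Omega
\end{equation}
for some constant $C$; see \cite{BW15} and Lemma \ref{lmaFirst}. Here $F(t)=\int_0^tf$, and $H$ is the sum of the principal curvatures, which are positive on spheres. We then call $\Omega$ \emph{stationary} for $\Lambda_q$. The constant $C$ is a Lagrange multiplier and is not known in advance. The following problem was raised by Bandle and Wagner \cite{BW15}, and was stated as a conjecture by Li, Wei and Yao \cite[Conjecture 1.1]{LWY25}.

\begin{conj}\label{conj}
Balls are the only stationary domains for the Robin torsional rigidity, whatever the value of $\beta>0$.
\end{conj}

Formally, the limit $\beta\to\infty$ is Serrin's theorem \cite{Ser71,Wei71}, and the limit $\beta\to0$ is Alexandrov's theorem on hypersurfaces of constant mean curvature. Both can be proved by moving planes. For $0<\beta<\infty$, none of $u$, $|\nabla u|$, $H$ is known to be constant on $\partial\Omega$, and reflection gives no usable comparison there. As a partial substitute, monotonicity of the torsion function was proved in \cite{LWY25} for a class of symmetric planar domains whose curvature is at least $-\beta$.

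We recall what is known about Conjecture \ref{conj}. Let $\kappa_{\min}$ be the minimum of the principal curvatures over $\partial\Omega$. Gavitone and Molinarolo \cite{GM25} obtained rigidity when $\kappa_{\min}\ge-\beta$ and, in addition, $C$ equals the constant of the ball of radius $n|\Omega|/|\partial\Omega|$. Barbato and Molinarolo \cite{BM26} replaced this equality by a one-sided inequality and treated the $p$-Laplacian. Li and Yang \cite{LY26} removed the assumption on $C$ in the plane. They proved the conjecture for simply connected planar domains, and for multiply connected ones under a curvature condition, and they extended their method to positive nonincreasing $f$. To our knowledge, for $n\ge3$ the conjecture has remained open even for convex domains, and for the eigenvalue the convex case has remained open in every dimension.

\smallskip
\noindent\textbf{Question A.} Let $\Omega\subset\R^n$ be stationary for the Robin torsional rigidity or for the first Robin eigenvalue. If $\Omega$ is convex, must it be a ball? If $\Omega$ is a local optimizer, must it be a ball?
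\smallskip

Our first theorem answers the first half of this question.

\begin{thm}\label{thmConvex}
Let $n\ge2$, $\beta>0$ and $1\le q\le2$, and let $\Omega\subset\R^n$ be a smooth domain which is stationary for $\Lambda_q$. If $\Omega$ is convex, then $\Omega$ is a ball. More generally, $\Omega$ is a ball if
\begin{equation}\label{eqCurv}
\kappa_{\min}\ge-\frac{\delta(1+2\delta)}{1+\delta}\,\beta
\quad\text{and}\quad
\min_{\partial\Omega}H\ge-(4^\delta-1)\,\beta,
\end{equation}
where $\delta=1-\frac{n(q-1)}{n+2}>0$.
\end{thm}

Nothing is assumed about $C$ or about the topology of $\Omega$. For the torsion problem, \eqref{eqCurv} reads $\kappa_{\min}\ge-\frac32\beta$ and $H\ge-3\beta$. When $n\le4$ this follows from the condition $\kappa_{\min}\ge-\beta$ of \cite{LWY25,GM25}. Note also that any given smooth domain satisfies \eqref{eqCurv} once $\beta$ is large. We prove the result for every positive, nondecreasing and concave $f$; see Proposition \ref{propSemi}.

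The proof rests on a weighted integral identity (Proposition \ref{propId}). Like the identities in \cite{MP20} for the Dirichlet torsion problem, it combines a formula of Reilly type \cite{Rei77} with the Pohozaev identity. An unweighted formula for the Robin torsion function was used in \cite{GM25}. To treat nonconstant $f$, we work with the traceless Hessian of a function of $u$, as in \cite{Oba71,GS81}. That function is read off from a radial solution, in the spirit of the pseudo-radial functions of \cite{ABM25}. The main new point is the choice of the weight. It is built from the radial solution having the \emph{same} constant $C$, and \eqref{eqOver}, together with the lower bound on $H$, forces it to be positive.

For the second half of Question A, we call $\Omega$ \emph{stable} for $\Lambda_q$ if
\begin{equation}\label{eqStable}
\liminf_{t\to0}\frac{\Lambda_q(\Phi_t(\Omega))-\Lambda_q(\Omega)}{t^2}\ge0
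\end{equation}
for every smooth family of diffeomorphisms $\Phi_t$ of $\R^n$ with $\Phi_0=\mathrm{id}$ and $|\Phi_t(\Omega)|=|\Omega|$. Local minimizers of $\Lambda_q$ at fixed volume are stable, and so are stationary domains with nonnegative second variation.

\begin{thm}\label{thmStable}
Let $n\ge3$, $\beta>0$ and $1\le q\le2$. Every smooth domain in $\R^n$ which is stable for $\Lambda_q$ is a ball. In particular, among smooth domains of given volume, balls are the only local maximizers of the Robin torsional rigidity and the only local minimizers of the first Robin eigenvalue.
\end{thm}

This is the analogue of the theorem of Barbosa and do Carmo \cite{BdC84} on stable hypersurfaces of constant mean curvature. We prove it by averaging the second variation over conformal motions of concentric spheres. Averaging over the conformal fields of a sphere goes back to Lawson and Simons \cite{LS73}.

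In the plane, we obtain the counterpart of the theorem of Li and Yang for the eigenvalue.

\begin{thm}\label{thmPlane}
Let $\beta>0$. Every smooth simply connected domain in $\R^2$ which is stationary for the first Robin eigenvalue is a disk.
\end{thm}

Here we borrow from \cite{LY26} the normalized Airy stress function and the idea of minimizing an auxiliary function calibrated on disks. Their superharmonic quartic envelope is replaced by a two-point function built from Bessel functions.

We do not prove Conjecture \ref{conj} in its unrestricted form. In particular, for $n\ge3$ our results say nothing about unstable stationary domains which violate \eqref{eqCurv}.

\textbf{Outline of the paper.} Theorems \ref{thmConvex}, \ref{thmStable} and \ref{thmPlane} are proved in Sections \ref{SecConvex}, \ref{SecStable} and \ref{SecPlane}, respectively.

\section{The proof of rigidity under the curvature condition}\label{SecConvex}

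We assume that $f\in C([0,\infty))\cap C^2((0,\infty))$. Solutions of \eqref{eqState} are taken in $C^2(\overline\Omega)$, and so they also belong to $C^3(\Omega)$. We use the following notation.
\begin{itemize}
\item $\nabla_\tau$, $\dv_\tau$ and $\Delta_\tau$ are the tangential gradient, divergence and Laplacian on $\partial\Omega$.
\item $\II$ is the second fundamental form of $\partial\Omega$. It is nonnegative if $\Omega$ is convex, and its trace is $H$.
\item $K(t)=2F(t)-C$. Inside integrals and vector fields, functions of one variable such as $K$ and $f$ are evaluated at $u$.
\end{itemize}
By the Robin condition, \eqref{eqOver} is equivalent to
\begin{equation}\label{eqOver2}
\beta Hu^2=K(u)+\beta^2u^2-|\nabla_\tau u|^2\quad\text{on }\partial\Omega.
\end{equation}
We first recall the first variation formula and the Pohozaev identity.

\begin{lma}\label{lmaFirst}
Let $u$ solve \eqref{eqState} and let $C\in\R$. For every smooth vector field $X$,
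\begin{equation}\label{eqFirst}
\begin{aligned}
&\int_\Omega\big[(|\nabla u|^2-K)\dv X-2\nabla u\cdot DX\,\nabla u\big]dx+\beta\int_{\partial\Omega}u^2\dv_\tau X\,d\sigma\\
&\qquad=\int_{\partial\Omega}\big(|\nabla u|^2-2\beta^2u^2+\beta Hu^2-K\big)X\cdot\nu\,d\sigma.
\end{aligned}
\end{equation}
In particular, if \eqref{eqOver} holds, then
\begin{equation}\label{eqPoh}
\int_\Omega\big[nK-(n-2)|\nabla u|^2\big]dx=(n-1)\beta\int_{\partial\Omega}u^2d\sigma.
\end{equation}
\end{lma}

\begin{proof}
The first integrand is the divergence of $(|\nabla u|^2-K)X-2(X\cdot\nabla u)\nabla u$. The normal component of this field is $(|\nabla u|^2-K-2\beta^2u^2)X\cdot\nu+\beta X\cdot\nabla_\tau(u^2)$. Now \eqref{eqFirst} follows from $\int_{\partial\Omega}\dv_\tau(u^2X)\,d\sigma=\int_{\partial\Omega}Hu^2X\cdot\nu\,d\sigma$. The choice $X=x$ gives \eqref{eqPoh}.
\end{proof}

The next identity contains a free function $a$, which will be chosen afterwards.

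\begin{prop}\label{propId}
Let $u$ solve \eqref{eqState} and \eqref{eqOver}. Let $a\in C^1((0,\infty))$ be positive, and let $\varphi$ satisfy $\varphi'=2(n-1)a$. Put
\[
w=-\int_1^u\frac{dt}{a(t)},\qquad N=\Delta w=\frac fa+\frac{a'}{a^2}|\nabla u|^2,\qquad E=D^2w-\frac Nn I,
\]
\[
Z=(N-n)\Big(|\nabla u|^2+K-\frac{\varphi N}{n}\Big),
\]
and define, for $t>0$,
\begin{align*}
h_0(t)&=(n-1)ta(t)+\Big(1-\frac{2ta'(t)}{a(t)}\Big)\varphi(t),\\
h_1(t)&=\varphi(t)-(n-1)ta(t),\\
h_2(t)&=K(t)+\beta^2t^2-(n-1)ta(t).
\end{align*}
Then
\begin{equation}\label{eqId}
\int_\Omega\big[\varphi|E|^2+(n-1)Z\big]dx
+\int_{\partial\Omega}\frac{\beta h_0|\nabla_\tau u|^2+\varphi\,\II(\nabla_\tau u,\nabla_\tau u)+\beta h_1h_2}{a^2}\,d\sigma=0.
\end{equation}
\end{prop}

\begin{proof}
Consider the vector field
\[
Y=\varphi\,(D^2w\,\nabla w-N\nabla w)+(n-1)\big(|\nabla u|^2+\varphi+K\big)\nabla w.
\]
Since $\nabla w=-\nabla u/a$ and $D^2w=-D^2u/a+a'\,\nabla u\otimes\nabla u/a^2$, we have
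\begin{equation}\label{eqYu}
D^2w\,\nabla w-N\nabla w=a^{-2}(D^2u\,\nabla u-\Delta u\,\nabla u).
\end{equation}
Hence $Y\in C^1(\Omega)\cap C(\overline\Omega)$. We compute its divergence and its flux separately.

\textbf{Part 1.} We claim that
\begin{equation}\label{eqDiv}
\dv Y=\varphi|E|^2+(n-1)Z+(n-1)\big[nK-(n-2)|\nabla u|^2\big].
\end{equation}
By \eqref{eqYu}, neither side involves $a''$, so by approximation we may assume $a\in C^2$. Write $P=|\nabla w|^2$, so that $|\nabla u|^2=a^2P$ and $N=f/a+a'P$. We have
\[
\nabla a=-aa'\nabla w,\qquad \nabla\varphi=-2(n-1)a^2\nabla w,\qquad \nabla K=-2af\nabla w,
\]
and therefore
\begin{align*}
\dv\big(\varphi(D^2w\nabla w-N\nabla w)\big)&=\varphi\Big(|E|^2-\frac{n-1}nN^2\Big)\\
&\quad-2(n-1)a^2\big(D^2w[\nabla w,\nabla w]-NP\big),\\
\dv(a^2P\,\nabla w)&=2a^2D^2w[\nabla w,\nabla w]+a^2NP-2a^2a'P^2,\\
\dv\big((\varphi+K)\nabla w\big)&=(\varphi+K)N-2(n-1)a^2P-2afP.
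\end{align*}
Add $n-1$ times the last two formulas to the first. The terms $D^2w[\nabla w,\nabla w]$ cancel, and $a^2a'P^2+afP=a^2NP$. We obtain
\[
\dv Y=\varphi|E|^2+(n-1)\Big[-\frac{\varphi N^2}n+\big(|\nabla u|^2+\varphi+K\big)N-2(n-1)|\nabla u|^2\Big].
\]
Expanding $Z$ shows that this is \eqref{eqDiv}. Together with \eqref{eqPoh}, it gives
\begin{equation}\label{eqInt}
\int_\Omega\big[\varphi|E|^2+(n-1)Z\big]dx=\int_{\partial\Omega}\big[Y\cdot\nu-(n-1)^2\beta u^2\big]d\sigma.
\end{equation}

\textbf{Part 2.} A tangential derivative of the Robin condition yields
\[
D^2u[\nabla_\tau u,\nu]=-\beta|\nabla_\tau u|^2-\II(\nabla_\tau u,\nabla_\tau u).
\]
Also, $\Delta u-D^2u[\nu,\nu]=\Delta_\tau u-\beta Hu$ on $\partial\Omega$. Set $G=K+\beta^2u^2$. Using \eqref{eqOver2} in the second step, we find
\begin{align*}
(D^2u\nabla u-\Delta u\nabla u)\cdot\nu
&=\beta u\Delta_\tau u-\beta^2Hu^2-\beta|\nabla_\tau u|^2-\II(\nabla_\tau u,\nabla_\tau u)\\
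&=\beta u\Delta_\tau u-\beta G-\II(\nabla_\tau u,\nabla_\tau u).
\end{align*}
Since $\partial_\nu w=\beta u/a$, it follows that
\[
Y\cdot\nu=\frac{\varphi}{a^2}\big[\beta u\Delta_\tau u-\beta G-\II(\nabla_\tau u,\nabla_\tau u)\big]+(n-1)\frac{\beta u}{a}\big(|\nabla_\tau u|^2+\varphi+G\big).
\]
We integrate the term with $\Delta_\tau u$ by parts on $\partial\Omega$. As $(t\varphi/a^2)'=(h_0+(n-1)ta)/a^2$, the total coefficient of $|\nabla_\tau u|^2$ becomes $-\beta h_0/a^2$. The terms without derivatives on the right-hand side of \eqref{eqInt} add up to
\[
-\frac{\beta}{a^2}\big[\varphi G-(n-1)ua(\varphi+G)+(n-1)^2u^2a^2\big]=-\frac{\beta h_1h_2}{a^2}.
\]
This proves \eqref{eqId}.
\end{proof}

We now look for $a$ and $\varphi$ which give \eqref{eqId} a sign. For the rest of this section we assume:
\begin{equation}\label{eqf}
f\text{ is positive, nondecreasing and concave on }(0,\infty).
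\end{equation}
Then $0\le tf'(t)\le f(t)$ and $2F(t)\ge tf(t)$. We set
\begin{equation}\label{eqDelta}
\gamma=\sup_{t>0}\frac{tf'(t)}{f(t)}\in[0,1],\qquad\theta=\frac{n\gamma}{n+2},\qquad\delta=1-\theta>0.
\end{equation}
For $M>0$, let $U$ be the solution of
\begin{equation}\label{eqODE}
U''+\frac{n-1}{r}U'+f(U)=0,\qquad U(0)=M,\quad U'(0)=0,
\end{equation}
on the maximal interval $[0,r_*)$ on which it is positive. Integrating once gives
\begin{equation}\label{eqA}
U'(r)=-rA(r),\qquad A(r):=\int_0^1s^{n-1}f(U(rs))\,ds\ge\frac{f(U(r))}{n}>0.
\end{equation}
Thus $U$ is strictly decreasing. It cannot have a positive limit as $r\to r_*$, for then $r_*=\infty$ and $U'\to-\infty$. So $U$ maps $[0,r_*)$ bijectively onto $(0,M]$, and we may define
\begin{equation}\label{eqDefa}
a(U(r))=A(r)\ \text{ for }0\le r<r_*,\qquad
a(t)=\frac{f(M)}n\Big(\frac{f(t)}{f(M)}\Big)^{\frac n{n+2}}\ \text{ for }t\ge M.
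\end{equation}
With this choice, the function $w$ associated with $u=U(|x|)$ is $|x|^2/2$ up to a constant.

\begin{lma}\label{lmaa}
The function $a$ is positive, concave and of class $C^1$ on $(0,\infty)$, and
\begin{equation}\label{eqElast}
0\le ta'(t)\le\theta a(t)\quad\text{for all }t>0.
\end{equation}
Moreover,
\begin{equation}\label{eqfa}
f(U)/a(U)=n-r^2a'(U)\quad\text{on }[0,r_*).
\end{equation}
\end{lma}

\begin{proof}
Differentiating \eqref{eqA} gives $A'=-rkA=kU'$, where
\[
k(r)=\frac1{A(r)}\int_0^1s^{n+1}f'(U(rs))A(rs)\,ds.
\]
Here $k\in C^1([0,r_*))$, $k\ge0$ and $k(0)=f'(M)/(n+2)$. Hence $a\in C^1((0,M])$ and $a'(U)=k$. The integral formulas for $A$ and $kA$ imply
\[
rA'+nA=f(U),\qquad r(kA)'+(n+2)kA=f'(U)A.
\]
The first relation is \eqref{eqfa}, and the second becomes
\begin{equation}\label{eqk}
rk'=f'(U)-(n+2)k+r^2k^2.
\end{equation}
Let $\mu(r)=\exp(-2\int_0^rsk(s)\,ds)$. Differentiating \eqref{eqk} for $r>0$, we get
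\[
rk''+(n+3-2r^2k)k'=f''(U)U'+2rk^2\ge0.
\]
So $r^{n+3}\mu k'$ is nondecreasing, and it vanishes at $r=0$. Therefore $k'\ge0$. As $U$ is decreasing, $a$ is concave on $(0,M]$.

Next, let $\eta=Uk/A$, which is the value of $ta'(t)/a(t)$ at $t=U(r)$. By \eqref{eqk}, \eqref{eqDelta} and \eqref{eqfa},
\begin{align*}
r\eta'&=\frac{Uf'(U)}A-(n+2)\eta+r^2k(2\eta-1)\\
&\le n\gamma-(n+2)\eta+r^2k(2\eta-1-\gamma)\le-(n+2-2r^2k)(\eta-\theta),
\end{align*}
where the last step uses $2\theta\le1+\gamma$. So $r^{n+2}\mu(\eta-\theta)$ is nonincreasing, and it vanishes at $r=0$. This proves \eqref{eqElast} on $(0,M]$.

On $[M,\infty)$, the function $a$ is an increasing concave function of $f$, hence concave, and $a'/a=\frac n{n+2}f'/f$. This gives \eqref{eqElast} there. It also shows that the right derivative of $a$ at $M$ is $f'(M)/(n+2)=k(0)$, so the two pieces join to a concave $C^1$ function.
\end{proof}

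By \eqref{eqElast}, $a(t)/t^\theta$ is nonincreasing, that is,
\begin{equation}\label{eqPower}
\frac{a(t)}t\ge\frac{a(s)}s\Big(\frac st\Big)^\delta\quad\text{for }0<t\le s.
\end{equation}
Consequently $-U'/U=r\,a(U)/U$ has positive derivative and increases from $0$ to $\infty$ on $[0,r_*)$. There is thus a unique $R\in(0,r_*)$ with $U'(R)+\beta U(R)=0$. We write $m=U(R)$, so that
\begin{equation}\label{eqR}
Ra(m)=\beta m.
\end{equation}
The function $U(|x|)$ solves \eqref{eqState} and \eqref{eqOver} in the ball $B_R$, with the constant
\begin{equation}\label{eqCM}
C(M)=\beta^2m^2+2F(m)-(n-1)ma(m).
\end{equation}

\begin{lma}\label{lmaM}
If $u$ solves \eqref{eqState} and \eqref{eqOver} in a smooth domain $\Omega$, then $C=C(M)$ for some $M>0$.
\end{lma}

\begin{proof}
Testing \eqref{eqState} with $u$ gives $\int_\Omega|\nabla u|^2dx+\beta\int_{\partial\Omega}u^2d\sigma=\int_\Omega uf(u)\,dx$. Combining this with \eqref{eqPoh} and $2F(t)\ge tf(t)$, we obtain
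\begin{equation}\label{eqCpos}
nC|\Omega|\ge\int_\Omega\big[2nF(u)-(n-1)uf(u)\big]dx\ge\int_\Omega uf(u)\,dx>0.
\end{equation}
It therefore suffices to show that $C(M)$ takes every positive value.

The solution of \eqref{eqODE} depends continuously on $M$, and $-U'/U$ is strictly increasing. Hence $R$ and $C(M)$ are continuous in $M$. Since $U'^2+2F(U)$ is nonincreasing in $r$, we have $C(M)\le2F(M)$, which tends to $0$ as $M\to0$.

On the other hand, \eqref{eqA} and \eqref{eqPower} give
\[
\frac{R^2}2=\int_m^M\frac{dt}{a(t)}\le\frac{M}{\delta a(M)}.
\]
As $a$ is nondecreasing, $U(r)\ge M-a(M)r^2/2\ge M/2$ whenever $r^2\le\delta R^2/2$. Applying \eqref{eqCpos} in $B_R$, we conclude that
\[
nC(M)\ge\Big(\frac\delta2\Big)^{n/2}\frac M2f\Big(\frac M2\Big)\to\infty\quad\text{as }M\to\infty.\qedhere
\]
\end{proof}

From now on $M$ is such that $C=C(M)$, the function $a$ is given by \eqref{eqDefa}, and
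\begin{equation}\label{eqphi}
\varphi(t)=(n-1)\Big(ma(m)+2\int_m^ta(s)\,ds\Big),\qquad W(t)=\varphi(t)-K(t).
\end{equation}
By \eqref{eqODE}, the functions $U'^2+K(U)$ and $\varphi(U)$ have the same derivative $2(n-1)a(U)U'$. By \eqref{eqCM}, they agree at $r=R$. For $t\ge M$ we have $na\le f$, so $W'=2(n-1)a-2f<0$ there. Hence
\begin{equation}\label{eqW}
W(U)=U'^2=r^2a(U)^2\ \text{ on }[0,r_*),\qquad W<0\ \text{ on }(M,\infty).
\end{equation}

\begin{lma}\label{lmaSigns}
With these choices, the quantities in Proposition \ref{propId} have the following properties.
\begin{enumerate}
\item $Z\ge0$ in $\Omega$.
\item $h_1(t)h_2(t)>0$ for $t\ne m$, and $h_1(m)=0$.
\item If $\varphi(t)>0$, then $h_0(t)\ge\frac{\delta(1+2\delta)}{1+\delta}\varphi(t)$.
\item If $\varphi(t)\le0$, then $K(t)+\beta^2t^2<-(4^\delta-1)\beta^2t^2$.
\end{enumerate}
\end{lma}

\begin{proof}
Write $\eta=ta'(t)/a(t)\in[0,\theta]$. By \eqref{eqPower}, $a(s)\ge sa(m)/m$ on $(0,m]$, so $\varphi(0^+)\le0$. Since $a$ lies below its tangent line at $t$,
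\begin{equation}\label{eqphiUp}
\varphi(t)\le2(n-1)\int_0^ta(s)\,ds\le(n-1)(2-\eta)\,ta(t).
\end{equation}
Multiplying by $a'\ge0$ and using $\eta(2-\eta)\le1$, we find $\varphi a'\le(n-1)a^2$. Thus
\begin{equation}\label{eqrho}
\rho:=1-\frac{\varphi a'}{na^2}>0\quad\text{on }(0,\infty).
\end{equation}

(1) At a point where $u\le M$, \eqref{eqfa} and \eqref{eqW} give $N-n=a'(|\nabla u|^2-W)/a^2$. The second factor of $Z$ equals $|\nabla u|^2-W-\varphi(N-n)/n$. Hence
\[
Z=\frac{a'\rho}{a^2}\big(|\nabla u|^2-W\big)^2\ge0.
\]
At a point where $u>M$, we have $N\ge f/a\ge n$, and the second factor of $Z$ equals
\[
\rho|\nabla u|^2+g,\qquad\text{where } g=K-\frac{\varphi f}{na}.
\]
Now $g(M)=-W(M)=0$. On $(M,\infty)$, \eqref{eqDefa} gives $(f/a)'=\frac2n fa'/a^2$, so
\[
g'=2f-\frac{2(n-1)}nf-\frac{2\varphi fa'}{n^2a^2}=\frac{2f\rho}{n}>0.
\]
Both factors of $Z$ are therefore nonnegative.

(2) We have $h_1(m)=0$ and $h_1'=(n-1)(a-ta')>0$, so $h_1$ has the sign of $t-m$. Moreover, $h_2=h_1+\beta^2t^2-W$. Since $-U'/U$ is increasing and equals $\beta$ at $R$, \eqref{eqW} shows that $\beta^2t^2-W(t)$ also has the sign of $t-m$.

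(3) By \eqref{eqphiUp}, $h_0\ge\big(\frac1{2-\eta}+1-2\eta\big)\varphi$. The factor in parentheses is decreasing in $\eta\in[0,1]$, and its value at $\eta=\theta=1-\delta$ is $\delta(1+2\delta)/(1+\delta)$.

(4) Suppose that $\varphi(t)\le0$. Then $t<m$, and $\varphi(t)\ge(n-1)a(m)(2t-m)$ because $a$ is nondecreasing. So $t\le m/2$, and $t=U(r)$ with $r>R$. From \eqref{eqW}, \eqref{eqPower} and \eqref{eqR},
\[
\frac{W(t)}{t^2}=r^2\frac{a(t)^2}{t^2}>4^\delta R^2\frac{a(m)^2}{m^2}=4^\delta\beta^2.
\]
Since $K(t)=\varphi(t)-W(t)\le-W(t)$, the claim follows.
\end{proof}

We can now prove rigidity for the semilinear problem.

\begin{prop}\label{propSemi}
Let $f$ satisfy \eqref{eqf}, and let $u$ solve \eqref{eqState} and \eqref{eqOver} in a smooth domain $\Omega\subset\R^n$. If \eqref{eqCurv} holds with $\delta$ as in \eqref{eqDelta}, then $\Omega$ is a ball and $u$ is radial.
\end{prop}

\begin{proof}
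Choose $M$ by Lemma \ref{lmaM}, and let $a$ and $\varphi$ be as above. If $\varphi(u)\le0$ at some boundary point, then \eqref{eqOver2} and Lemma \ref{lmaSigns}(4) give $H<-(4^\delta-1)\beta$ at that point, contrary to \eqref{eqCurv}. So $\varphi(u)>0$ on $\partial\Omega$. Since $u$ is superharmonic and $\varphi$ is increasing, $\varphi(u)>0$ on $\overline\Omega$.

By Lemma \ref{lmaSigns}(3) and the first inequality in \eqref{eqCurv},
\[
\beta h_0|\nabla_\tau u|^2+\varphi\,\II(\nabla_\tau u,\nabla_\tau u)\ge0\quad\text{on }\partial\Omega.
\]
The remaining terms of \eqref{eqId} are nonnegative by Lemma \ref{lmaSigns}(1) and (2). Hence $E=0$ in $\Omega$ and $u=m$ on $\partial\Omega$.

Taking the distributional divergence of $D^2w=\frac NnI$ gives $\nabla N=\frac1n\nabla N$, so $N$ is constant. It is positive, because $N\ge f/a$. Therefore $w=\frac N{2n}|x-x_0|^2+\mathrm{const}$ for some $x_0\in\R^n$. As $w$ is constant on $\partial\Omega$, the domain is a ball centered at $x_0$. Finally, $u$ is a function of $w$, so it is radial.
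\end{proof}

\begin{proof}[Proof of Theorem \ref{thmConvex}]
The function $f(t)=\Lambda_q(\Omega)t^{q-1}$ satisfies \eqref{eqf}, with $\gamma=q-1$. Convex domains satisfy \eqref{eqCurv}. The theorem follows from Proposition \ref{propSemi}.
\end{proof}

\begin{rmks}
For $f\equiv1$ everything is explicit. We have $a\equiv1/n$, the number $m$ is the positive root of $\beta^2m^2+\frac{n+1}nm=C$, and \eqref{eqId} becomes
\begin{align*}
&\int_\Omega(2u-m)\Big|D^2u+\frac In\Big|^2dx
+\beta\int_{\partial\Omega}(u-m)^2\Big(\beta^2(u+m)+\frac{n+1}n\Big)d\sigma\\
&\qquad+\int_{\partial\Omega}\big[\beta(3u-m)|\nabla_\tau u|^2+(2u-m)\,\II(\nabla_\tau u,\nabla_\tau u)\big]d\sigma=0.
\end{align*}
The condition $H\ge-3\beta$ is used only to ensure that $u>m/2$.
\end{rmks}

\section{Stable domains}\label{SecStable}

Throughout this section $\Omega$ is stable for $\Lambda_q$, $u$ is the positive minimizer in \eqref{eqLambda}, and $\Lambda=\Lambda_q(\Omega)$. Thus $K(t)=\frac{2\Lambda}qt^q-C$, where $C$ is fixed in Lemma \ref{lmaQ} below. For a bounded Borel matrix field $S$ on $\overline\Omega\setminus\{0\}$ which is uniformly close to $I$, put
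\[
\mathcal L(S)=\int_\Omega\big(|S^{-T}\nabla u|^2-K(u)\big)\det S\,dx+\beta\int_{\partial\Omega}u^2\,|S^{-T}\nu|\det S\,d\sigma.
\]
Taylor expansion of the integrands gives
\begin{equation}\label{eqTaylor}
\mathcal L(I+B)=\mathcal L(I)+L(B)+Q(B)+O(\sup|B|^3),
\end{equation}
with $L$ linear and $Q$ quadratic. By dominated convergence, $L$ and $Q$ are continuous under bounded pointwise convergence on $\overline\Omega\setminus\{0\}$. For smooth $X$, the number $L(DX)$ is the left-hand side of \eqref{eqFirst}.

Let $\mathcal H$ be the space of vector fields which are smooth on $\R^n\setminus\{0\}$ and positively homogeneous of degree one.

\begin{lma}\label{lmaQ}
The domain $\Omega$ is stationary. If $C$ is the constant in \eqref{eqOver}, then $L(DX)=0$ for all $X\in\mathcal H$, and
\[
Q(DX)\ge0\quad\text{for all }X\in\mathcal H\text{ with }\int_\Omega\dv X\,dx=0.
\]
\end{lma}

\begin{proof}
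First let $C$ be arbitrary, and let $X$ be smooth on $\R^n$, with $DX$ bounded and $\int_\Omega\dv X\,dx=0$. Let $\Phi_t=c(t)(\mathrm{id}+tX)$, where $c(t)=1+O(t^2)$ is chosen so that $\Omega_t=\Phi_t(\Omega)$ has volume $|\Omega|$. Set $v_t=u\circ\Phi_t^{-1}$ and $s_t=\int_{\Omega_t}v_t^q\,dx$. By \eqref{eqStable} and the convexity of $s\mapsto s^{2/q}$,
\[
\int_{\Omega_t}|\nabla v_t|^2dx+\beta\int_{\partial\Omega_t}v_t^2d\sigma\ge\Lambda_q(\Omega_t)s_t^{2/q}\ge\Lambda+\frac{2\Lambda}q(s_t-1)+o(t^2).
\]
After a change of variables this reads $\mathcal L(D\Phi_t)\ge\mathcal L(I)+o(t^2)$. By \eqref{eqTaylor},
\begin{equation}\label{eqSecond}
tL(DX)+(c(t)-1)L(I)+t^2Q(DX)\ge o(t^2).
\end{equation}
In particular $L(DX)=0$ whenever $\int_{\partial\Omega}X\cdot\nu\,d\sigma=0$. In view of \eqref{eqFirst}, condition \eqref{eqOver} holds for some constant, and we let $C$ be that constant. Then $L(DX)=0$ for all smooth $X$. In particular $L(I)=0$, and \eqref{eqSecond} gives $Q(DX)\ge0$ for the fields considered above.

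Now let $X\in\mathcal H$, and let $\zeta$ be a smooth function which vanishes near $0$ and equals $1$ on $[1,\infty)$. The fields $X_\varepsilon=\zeta(|x|/\varepsilon)X$ are smooth, and $DX_\varepsilon\to DX$ boundedly and pointwise on $\R^n\setminus\{0\}$. Hence $L(DX)=0$. If $\int_\Omega\dv X\,dx=0$, there are numbers $c_\varepsilon\to0$ such that $\int_\Omega\dv(X_\varepsilon-c_\varepsilon x)\,dx=0$. Then $Q(DX)=\lim Q(DX_\varepsilon-c_\varepsilon I)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmStable}]
We place the origin at a minimum point of the coercive $C^1$ function $z\mapsto\int_\Omega|x-z|\,dx$. Writing $x=r\omega$ with $r=|x|$, we then have
\begin{equation}\label{eqCenter}
\int_\Omega\omega\,dx=0.
\end{equation}
For a vector $\xi$ at $x\ne0$, let $\xi^\perp=\xi-(\xi\cdot\omega)\omega$.

\textbf{Part 1.} We prove that
\begin{equation}\label{eqTrace}
2(n-3)\int_\Omega|(\nabla u)^\perp|^2dx+\beta\int_{\partial\Omega}u^2|\nu^\perp|^2\big(n-3+|\nu^\perp|^2\big)d\sigma\le0.
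\end{equation}
For $i=1,\dots,n$, the M\"obius transformation
\[
g^i_t(\omega)=\frac{\omega+\big(\sinh t+(\cosh t-1)\omega_i\big)e_i}{\cosh t+\omega_i\sinh t}
\]
is a conformal diffeomorphism of $\mathbb S^{n-1}$. It multiplies lengths by $e^{\ell_i}$, where
\[
\ell_i=-\log(\cosh t+\omega_i\sinh t).
\]
Define $\Phi^i_t(r\omega)=r\,g^i_t(\omega)$. Its differential sends $\omega$ to $g^i_t(\omega)$, and on the orthogonal complement of $\omega$ it coincides with $dg^i_t$. Therefore
\[
\det D\Phi^i_t=e^{(n-1)\ell_i},\qquad|(D\Phi^i_t)^{-T}\xi|^2=(\xi\cdot\omega)^2+e^{-2\ell_i}|\xi^\perp|^2.
\]
With $b=|\nu^\perp|^2$, this gives
\begin{equation}\label{eqLt}
\begin{aligned}
\mathcal L(D\Phi^i_t)={}&\int_\Omega e^{(n-1)\ell_i}\big[(\partial_ru)^2-K+e^{-2\ell_i}|(\nabla u)^\perp|^2\big]dx\\
&+\beta\int_{\partial\Omega}u^2e^{(n-1)\ell_i}\big(1-b+be^{-2\ell_i}\big)^{1/2}d\sigma.
\end{aligned}
\end{equation}

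Uniformly on $\R^n\setminus\{0\}$, we have $D\Phi^i_t=I+tDX_i+t^2DY_i+O(|t|^3)$ with $X_i,Y_i\in\mathcal H$. Differentiating the determinant at $t=0$ shows that $\dv X_i=-(n-1)\omega_i$, which has zero integral over $\Omega$ by \eqref{eqCenter}. By \eqref{eqTaylor} and Lemma \ref{lmaQ},
\begin{equation}\label{eqPos}
\frac{d^2}{dt^2}\Big|_{t=0}\mathcal L(D\Phi^i_t)=2Q(DX_i)+2L(DY_i)\ge0.
\end{equation}

We now sum over $i$. At $t=0$ we have $\ell_i=0$, $\partial_t\ell_i=-\omega_i$ and $\partial_t^2\ell_i=\omega_i^2-1$. Thus $\sum_i(\partial_t\ell_i)^2=1$ and $\sum_i\partial_t^2\ell_i=-(n-1)$. For any smooth function $\psi$ of one variable, it follows that
\[
\sum_{i=1}^n\frac{d^2}{dt^2}\Big|_{t=0}\big(e^{(n-1)\ell_i}\psi(\ell_i)\big)=\psi''(0)+(n-1)\psi'(0).
\]
The right-hand side vanishes for constant $\psi$, and it equals $-2(n-3)$ for $\psi=e^{-2\ell}$. For $\psi=(1-b+be^{-2\ell})^{1/2}$ we have $\psi'(0)=-b$ and $\psi''(0)=2b-b^2$, so it equals $-b(n-3+b)$. Now \eqref{eqLt} and \eqref{eqPos} yield \eqref{eqTrace}.

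\textbf{Part 2.} Since $n\ge3$ and $u>0$ on $\partial\Omega$, inequality \eqref{eqTrace} forces $\nu^\perp=0$ on $\partial\Omega\setminus\{0\}$. Hence $\nabla_\tau|x|^2=0$ on $\partial\Omega$, and each component of $\partial\Omega$ is a sphere centered at the origin. As $\Omega$ is connected, it is a ball or a spherical shell.

Suppose that it is a shell. By uniqueness $u$ is radial, and
\[
\frac d{dr}\big(u'^2+K(u)\big)=-\frac{2(n-1)}ru'^2\le0.
\]
By \eqref{eqOver2}, we have $u'^2+K(u)=\beta Hu^2$ on $\partial\Omega$. This quantity is negative on the inner sphere and positive on the outer one, a contradiction. Hence $\Omega$ is a ball.
\end{proof}

\section{Simply connected planar domains}\label{SecPlane}

Let $\Omega\subset\R^2$ be smooth, simply connected and stationary for $\Lambda_2$. After a dilation, which only changes the value of $\beta$, we may assume that $\Lambda_2(\Omega)=1$. Then $\Delta u=-u$ and $K(u)=u^2-C$. Let $s$ be the arc length on $\partial\Omega$ and $\tau$ the unit tangent, so that $\partial_s\nu=H\tau$. The next lemma is the construction of Li and Yang \cite{LY26}, written for our equation.

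\begin{lma}\label{lmaAiry}
There is a function $\Psi\in C^3(\overline\Omega)$ such that
\[
D^2\Psi=\big(K+|\nabla u|^2\big)I-2\nabla u\otimes\nabla u\ \text{ in }\Omega,\qquad\Psi=0,\quad\nabla\Psi=\beta u^2\nu\ \text{ on }\partial\Omega.
\]
\end{lma}

\begin{proof}
Let $T\in C^1(\overline\Omega)$ be the prescribed symmetric matrix. Then
\[
\partial_2T_{11}-\partial_1T_{12}=2(\Delta u+u)\partial_2u=0,
\]
and likewise $\partial_1T_{22}=\partial_2T_{12}$. Since $\Omega$ is simply connected, $T=D^2\Psi$ for some $\Psi$. On $\partial\Omega$, \eqref{eqOver2} gives
\[
\partial_s\nabla\Psi=T\tau=(K+\beta^2u^2-u_s^2)\tau+2\beta uu_s\nu=\partial_s(\beta u^2\nu).
\]
As $\partial\Omega$ is connected, we can subtract a linear function to arrange that $\nabla\Psi=\beta u^2\nu$ there. Then $\Psi$ is constant on $\partial\Omega$, and we subtract this constant.
\end{proof}

Let $j$ be the first positive zero of the Bessel function $J_0$, and put $y=-J_0'/J_0$ on $[0,j)$. Bessel's equation gives $(ry)'=r(1+y^2)$. We also have $y(0)=0$, $y'>0$ and $y(r)\to\infty$ as $r\to j$; this is the observation after \eqref{eqPower}, applied to $U=J_0$.

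\begin{proof}[Proof of Theorem \ref{thmPlane}]
For $x\in\overline\Omega$ and $z\in\R^2$ with $r=|x-z|<j$, define
\[
\mathcal B(x,z)=\Psi(x)-\nabla\Psi(x)\cdot(x-z)+ry(r)\,u(x)^2-\frac C2r^2.
\]
Note that $ry(r)$ is a smooth function of $x-z$. Since $\min_{\overline\Omega}u>0$, we have $\mathcal B\to\infty$ uniformly as $r\to j$. So $\mathcal B$ attains its minimum at some point $(x_0,z_0)$. We translate so that $z_0=0$, and we set $B(x)=\mathcal B(x,0)$. Let $\Omega'$ be the component of $\Omega\cap\{|x|<j\}$ whose closure contains $x_0$.

\textbf{Part 1.} We show that $B$ obeys the maximum principle. Let $J(x)=J_0(|x|)$, $v=u/J$ and
\[
\xi=J\nabla v=\nabla u+uy\,\frac xr.
\]
By Lemma \ref{lmaAiry} and the equation for $y$,
\begin{equation}\label{eqGradB}
\begin{aligned}
\nabla B&=-D^2\Psi\,x+2ryu\nabla u+(1+y^2)u^2x-Cx\\
&=2(x\cdot\nabla u+ryu)\nabla u+\big(y^2u^2-|\nabla u|^2\big)x
=2(x\cdot\xi)\xi-|\xi|^2x.
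\end{aligned}
\end{equation}
In particular $|\nabla B|=r|\xi|^2$. Since $u$ and $J$ solve the same linear equation, $\dv(J^2\nabla v)=0$. Taking the divergence in \eqref{eqGradB}, we obtain
\begin{align*}
\Delta B&=2J^2\nabla v\cdot\nabla(x\cdot\nabla v)-\dv\big(J^2|\nabla v|^2x\big)\\
&=-|\nabla v|^2\,x\cdot\nabla(J^2)=2ry|\xi|^2=2y|\nabla B|.
\end{align*}
Thus $\Delta B=V\cdot\nabla B$, with a vector field $V$ which is bounded away from the circle $\{|x|=j\}$. The strong maximum principle and the Hopf lemma therefore apply to $B$.

\textbf{Part 2.} We claim that $B$ is constant in $\Omega'$. If not, then by Part 1 we have $x_0\in\partial\Omega$ and $\partial_\nu B(x_0)<0$. For $x\in\partial\Omega$, Lemma \ref{lmaAiry} gives
\[
\mathcal B(x,z)\ge g\big(u(x)^2,r\big),\qquad g(t,r):=t\,r\big(y(r)-\beta\big)-\frac C2r^2,
\]
with equality if and only if $x-z=r\nu(x)$. For $t>0$ and small $r>0$ we have $g(t,r)<0=g(t,0)$. By the minimality of $(x_0,0)$, it follows that $x_0=r_0\nu(x_0)$ for some $r_0\in(0,j)$. Hence $\xi\cdot\tau=u_s$ at $x_0$, and \eqref{eqGradB} gives
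\[
0>\partial_\nu B(x_0)=r_0\big((\xi\cdot\nu)^2-u_s^2\big).
\]
So $u_s(x_0)\ne0$, and the values of $u^2$ on $\partial\Omega$ cover a neighborhood of $t_0=u(x_0)^2$. Consequently $(t_0,r_0)$ is an interior local minimum of $g$. The equation $\partial_tg=0$ there means $y(r_0)=\beta$. But then
\[
\partial_t^2g(t_0,r_0)=0,\qquad\partial_t\partial_rg(t_0,r_0)=r_0y'(r_0)>0,
\]
so the Hessian of $g$ is indefinite. This contradiction proves the claim.

\textbf{Part 3.} By Part 2 and the identity $|\nabla B|=r|\xi|^2$, the function $u$ is a constant multiple of $J$ in $\Omega'$. Since $u$ is bounded away from zero, the closure of $\Omega'$ does not meet $\{|x|=j\}$. Hence $\Omega'$ is open and closed in $\Omega$, and $\Omega'=\Omega$.

As $\partial_\nu u\ne0$, the origin does not lie on $\partial\Omega$, and the Robin condition becomes
\[
y(|x|)\,\frac{x\cdot\nu}{|x|}=\beta\quad\text{on }\partial\Omega.
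\]
Thus $y(|x|)\ge\beta$ on $\partial\Omega$, with equality at a boundary point farthest from the origin. Since $y$ is strictly increasing, $|x|$ is constant on $\partial\Omega$. Therefore $\Omega$ is a disk.
\end{proof}

\end{document}
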